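\documentclass{amsart}

\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\shC}{\mathscr{C}}
\newcommand{\CV}{\operatorname{CV}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\TSC}{\operatorname{TSC}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Aspherical alterations]{Aspherical alterations of surfaces over number fields}
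\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper algebraic surface over the field of algebraic numbers is dominated by a smooth projective surface whose universal covering is a contractible Stein manifold. Thus its total separable closure is an inverse limit of normal surfaces with aspherical minimal resolution. It also follows that every smooth complex projective surface has arbitrarily small deformations that are dominated by aspherical surfaces. This settles, in dimension two, the weak form of Gromov's domination question in which ball quotients are replaced by aspherical projective manifolds. The key step is to enlarge a family of pointed curves, by means of a refined Belyi map, so that it acquires a section attaining equality in the Milnor--Wood inequality. In the resulting family no cycle vanishes twice, and this makes sufficiently ramified coverings of the total space aspherical.
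\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

A connected complex variety is called \emph{aspherical} if its universal covering, in the classical topology, is contractible. Its homotopy type is then determined by its fundamental group. In topology such spaces are plentiful: by the hyperbolization procedures of Gromov, Davis and Januszkiewicz \cite{DJ}, every closed oriented smooth manifold receives a map of degree one from a closed aspherical manifold. These procedures replace simplices by curved pieces, and they do not respect complex structures.

Algebraic geometry has two classical ways to remove higher homotopy, both due to Artin. The first gives up compactness: every smooth variety is covered by aspherical Zariski open subsets (\cite{SGA4}, Expos\'e XI). The second gives up finiteness. It replaces an integral scheme $X_0$ by its \emph{total separable closure}
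$$
\TSC(X_0)=\varprojlim X_\lambda,
$$
where $X_\lambda$ runs through the normalizations of $X_0$ in the finite separable extensions of its function field \cite{Artin}. Schr\"oer \cite{Schroeer} studied the geometry of this limit. For separated algebraic schemes he showed that two irreducible closed subsets never have reducible intersection. On a surface, in particular, two distinct integral curves meet at most once (\cite{Schroeer}, Theorems 12.1 and 8.1). So the cycles responsible for the simplest spheres disappear in the limit.

It is natural to ask whether one can keep both compactness and finiteness, and remove all higher homotopy at a \emph{finite stage}: is every projective variety dominated by an aspherical smooth projective variety? For curves this is trivial. For surfaces the obvious attempts fail. Products of curves do not dominate all surfaces \cite{Schoen}. A ramified covering tends to create new spheres, even if one starts from an abelian surface (compare \cite{DCP}).

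Gromov asked the stronger question whether every variety has a deformation that is dominated by a ball quotient; we refer to Stover \cite{Stover}, Question 1.1. Stover answered the version for rational maps affirmatively for surfaces of Kodaira dimension at most zero. To our knowledge nothing comparable was known for arbitrary surfaces of general type, even if all aspherical projective manifolds are admitted. Fix an embedding $\Qbar\subset\CC$. Our main result is:

\begin{maintheorem}[compare Thm.\ \ref{main}]
Let $X$ be an integral proper surface over $\Qbar$. Then there is a smooth projective surface $Y$ over $\Qbar$ and a surjective morphism $Y\ra X$ such that the universal covering of $Y(\CC)$ is a contractible Stein manifold.
\end{maintheorem}

Consequently the $X_\lambda$ with aspherical minimal resolution are cofinal in $\TSC(X_0)$, for every integral proper surface $X_0$ over $\Qbar$. Moreover, the rational cohomology of every smooth projective surface over $\Qbar$ is a direct summand, as a Hodge structure, of the cohomology of the fundamental group of an aspherical surface. If deformations are allowed, as in Gromov's question, the ground field plays no role:

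\begin{maintheorem}[compare Cor.\ \ref{deformation}]
Every smooth complex projective surface has arbitrarily small deformations that are dominated by aspherical smooth projective surfaces.
\end{maintheorem}

The surfaces $Y$ are ramified coverings of families $\shC\ra B$ of stable pointed rational curves. The branch locus consists of the marked sections and the singular fibers. Coverings of this kind go back to Hirzebruch \cite{Hirzebruch} and to Bogomolov and Katzarkov \cite{BK}; see also \cite{EF}. Panov \cite{Panov} proved asphericity for coverings attached to certain special line arrangements. The difficulty for a general family is that one and the same cycle can vanish at two different places of the universal covering of the base, in which case the two thimbles combine to a sphere.

We exclude this by a numerical condition. If $B$ has genus $g$ and there are $r$ singular fibers, the Milnor--Wood inequality gives $-h^2\leq 2g-2+r$ for each marked section $h$. We call the family \emph{extremal} if equality holds for some $h$ and each singular fiber has just one node. In an extremal family no cycle vanishes twice. Together with Dahmani's theorem on the relations among large powers of Dehn twists \cite{Dahmani}, this gives the following criterion, which holds over $\CC$:

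\begin{maintheorem}[compare Thm.\ \ref{aspherical}]
Let $\shC\ra B$ be an extremal family, and let $U\subset\shC$ be the complement of the marked sections and the singular fibers. Then every connected finite \'etale covering of $U$ is dominated by another one in which the normalization of $\shC$ is smooth, projective and aspherical.
\end{maintheorem}

Extremal families look very special. The point is that over $\Qbar$ they account for all surfaces (Theorem \ref{existence}). The section $h$ is a Belyi map that passes through every collision of the other sections, with exactly the right order of contact.

Let us say clearly what is not proved. We do not produce ball quotients. For a surface with transcendental moduli we only reach its deformations. The method gives nothing in dimension three or more, because Belyi's Theorem is not available over function fields.

Here is the plan. Section \ref{BELYI} constructs Belyi maps with prescribed values and ramification indices. Section \ref{EXTREMAL} treats the Milnor--Wood inequality and its case of equality, and Section \ref{EXISTENCE} combines the two to obtain extremal families. In Section \ref{BOUNDARY} we describe the boundary of such a family by curves on a punctured sphere. Section \ref{KUMMER} introduces the ramified coverings, and Section \ref{ASPHERICITY} shows that they are aspherical. The applications to surfaces follow in Section \ref{SURFACES}. An appendix states Dahmani's theorem and explains why it applies.

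%===========================================================
\section{Belyi maps with prescribed ramification}
\label{BELYI}

Write $\Xi=\{0,1,\infty\}\subset\PP^1$, and let $\CV(\varphi)$ be the set of critical values of a nonconstant map $\varphi$ from a smooth projective curve to $\PP^1$. A \emph{Belyi map} is such a map with $\CV(\varphi)\subset\Xi$. We need Belyi maps that take each of the three values at prescribed points, with prescribed ramification indices. The argument follows the two proofs of Belyi \cite{Belyi1}, \cite{Belyi2}, with extra care at three points. Related refinements are due to Mochizuki \cite{Mochizuki}, who keeps given points away from $\Xi$, and to Buonerba \cite{Buonerba}, who sends given points to $\infty$ with arbitrary indices.

Call a function $\varphi\in\QQ(z)$ \emph{admissible} if it fixes each point of $\Xi$ and is unramified there. Compositions of admissible functions are admissible. The degree of a point of $\PP^1(\Qbar)$ means the degree of its residue field over $\QQ$.

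\begin{lemma}
\label{lower degree}
Let $\alpha\in\Qbar$ have degree $d\geq 2$. Then there is an admissible $\varphi$ such that $\varphi(\alpha)$ and all points of $\CV(\varphi)$ have degree less than $d$.
\end{lemma}

\proof
Let $P=z^d+az^{d-1}+\ldots$ be the minimal polynomial of $\alpha$. For $c\in\QQ\smallsetminus\{0,1\}$ put $\varphi_c=P(z)/(z-c)^d$. Then
$$
\varphi_c'=Q(z)/(z-c)^{d+1},\qquad Q=(z-c)P'-dP,
$$
and $\deg(Q)\leq d-1$. At infinity we have $\varphi_c=1+(a+dc)z^{-1}+\ldots$. Since $P(0)$ and $P(1)$ are nonzero, all but finitely many $c$ have the following two properties. The numbers $Q(0)$, $Q(1)$ and $a+dc$ are nonzero, and the values
$$
\varphi_c(0)=P(0)/(-c)^d,\qquad \varphi_c(1)=P(1)/(1-c)^d,\qquad\varphi_c(\infty)=1
$$
are distinct. For such $c$, the function $\varphi_c$ is unramified on $\Xi$ and sends $\alpha$ to $0$. Its critical points are $c$ and the roots of $Q$, so its critical values have degree less than $d$. Composing with a fractional linear transformation over $\QQ$ makes it admissible.
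\qed

\begin{lemma}
\label{rational point}
For each $\lambda\in\PP^1(\QQ)$ there is an admissible Belyi map $\varphi$ with $\varphi(\lambda)\in\Xi$.
\end{lemma}

\proof
We may assume $\lambda\notin\Xi$. Conjugation by the six fractional linear transformations that permute $\Xi$ preserves the class of admissible Belyi maps, so we may move $\lambda$ within its orbit under this group. Write $\lambda=-u_1/u_2$ with coprime integers, and put $u_3=-u_1-u_2$. The orbit consists of the numbers $-u_i/u_j$ with $i\neq j$. Exactly one of $u_1,u_2,u_3$ is even, and at least one of the other two has the opposite sign. We may therefore assume that $\lambda=a/b$ with positive integers $a,b$ whose sum $n=a+b$ is odd. In particular $n\geq 3$. Consider
$$
\beta(x)=\prod_{i=0}^n(x-i)^{(-1)^i\binom{n}{i}}.
$$
Comparing residues gives $\beta'/\beta=-n!/\prod_{i=0}^n(x-i)$. So all critical points lie in $\{0,1,\ldots,n,\infty\}$. The integers $0,\ldots,n$ are zeros or poles, and $\beta(\infty)=1$. Thus $\beta$ is a Belyi map. It has a simple zero at $x=0$ and a simple pole at $x=n$, and it is unramified at the half-integer $n/2$. There the factors with indices $i$ and $n-i$ cancel up to sign, so
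$$
\beta(n/2)=\prod_{i<n/2}(-1)^{\binom{n}{i}}=(-1)^{2^{n-1}}=1.
$$
The substitution $x=nz/(1+z)$ sends $0,1,\infty,\lambda$ to $0,n/2,n,a$. Hence $\varphi(z)=\beta(nz/(1+z))$ has the required properties.
\qed

\begin{proposition}
\label{finite set}
For each finite set $\Lambda\subset\PP^1(\Qbar)$ there is an admissible Belyi map $\beta$ with $\beta(\Lambda)\subset\Xi$.
\end{proposition}

\proof
Let $\varphi$ be admissible. If $\beta$ solves the problem for $\varphi(\Lambda)\cup\CV(\varphi)$, then $\beta\circ\varphi$ solves it for $\Lambda$. Note that $\varphi$ does not raise the degree of any point. If the largest degree $d$ occurring in $\Lambda$ is at least two, Lemma \ref{lower degree} thus reduces the number of points of degree $d$ and creates none of higher degree. By induction we may assume $\Lambda\subset\PP^1(\QQ)$. Now each application of Lemma \ref{rational point} reduces the number of points outside $\Xi$.
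\qed

\begin{theorem}
\label{belyi}
Let $B$ be a connected smooth projective curve over $\Qbar$, and let $\Sigma\subset B$ be a finite set of closed points. For each $b\in\Sigma$ choose $s(b)\in\Xi$ and an integer $m(b)\geq 1$. Then there is a Belyi map $h:B\ra\PP^1$ that takes the value $s(b)$ with ramification index exactly $m(b)$, for all $b\in\Sigma$.
\end{theorem}

\proof
By the approximation theorem for valuations, some nonconstant map $h_0:B\ra\PP^1$ has the prescribed values and indices. Apply Proposition \ref{finite set} to $\Lambda=\CV(h_0)$ and put $h=\beta\circ h_0$.
\qed

%===========================================================
\section{Extremal families}
\label{EXTREMAL}

Let $B$ be a connected smooth projective complex curve of genus $g$. By a \emph{stable family} we mean a flat family $\shC\ra B$ of stable curves of genus zero with $\nu\geq 4$ marked sections, having smooth generic fiber and at least one singular fiber. Near a node of a fiber the total space is given by $x_1x_2=t^m$, where $t$ is a local coordinate on $B$ and $m\geq 1$. We call $m$ the \emph{thickness} of the node.

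Let $\Delta\subset B$ be the set of points with singular fiber, and put
$$
r=|\Delta|,\qquad B^\circ=B\smallsetminus\Delta,\qquad \Pi=\pi_1(B^\circ).
$$
Some cross-ratio of four sections is nonconstant, and it takes the values $0,1,\infty$ only on $\Delta$. Hence $r\geq 3$, and $B^\circ=\Pi\backslash\HH$ is a quotient of the upper half plane by a free group. A \emph{cusp} is a parabolic fixed point $c\in\partial\HH$. It lies over a point of $\Delta$, and its stabilizer $\Pi_c$ is generated by a small loop around this point.

Let $U\subset\shC$ be the complement of the marked sections and the singular fibers. Then $U\ra B^\circ$ is a fiber bundle whose fiber $F$ is a sphere with $\nu$ punctures. We write $\Mod(F)$ for the group of mapping classes that fix each puncture. A \emph{curve on} $F$ is an isotopy class of simple closed curves with at least two punctures on each side, and $T_\gamma$ is the Dehn twist about the curve $\gamma$. Our general reference for these notions is \cite{FM}.

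Over $\HH$ the bundle becomes trivial. So each cusp $c$ determines a set of disjoint curves on $F$, the \emph{vanishing cycles}, one for each node in the corresponding fiber. This assignment is equivariant for the monodromy $\Pi\ra\Mod(F)$. A generator of $\Pi_c$ acts as the product of the $T_\gamma^m$, where $\gamma$ runs through the vanishing cycles and $m$ is the thickness. If there is only one vanishing cycle, we denote it by $\gamma_c$.

Each marked section $h$ lies in the smooth locus of $\shC\ra B$, and $-h^2=\deg(h^*\omega_{\shC/B})$. We bound this number with the inequality of Milnor \cite{Milnor} and Wood \cite{Wood}. This method is well known for sections of surface bundles and Lefschetz fibrations, see \cite{Smith} and \cite{BKM}. We give the argument because we need to know what happens in the case of equality. In spirit, that part is an instance of Matsumoto's rigidity theorem \cite{Matsumoto}.

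Let $\mathscr{H}$ be the group of increasing homeomorphisms of $\RR$ that commute with the translation $\zeta(x)=x+1$. The translation number $\rot:\mathscr{H}\ra\RR$ is invariant under conjugation, vanishes on elements with a fixed point, and satisfies
$$
\rot(a^{-1})=-\rot(a),\quad \rot(\zeta a)=\rot(a)+1,\quad |\rot(ab)-\rot(a)-\rot(b)|\leq 1,
$$
see \cite{Ghys}, Sections 5 and 6. In particular $|\rot([a,b])|\leq 1$.

\begin{lemma}
\label{milnor-wood}
Suppose that $[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_r=\zeta^e$ holds in $\mathscr{H}$, where $r\geq 2$ and each $c_j$ has a fixed point. Then $|e|\leq 2g-2+r$.
\end{lemma}

\proof
The element $\zeta^ec_r^{-1}$ has translation number $e$. It is a product of $g+r-1$ factors. Of these, $g$ have translation number in $[-1,1]$ and the others have translation number zero. So $|e|\leq g+(g+r-2)$.
\qed

\begin{proposition}
\label{inequality}
Each marked section $h$ of a stable family satisfies
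$$
-h^2\leq 2g-2+r.
$$
The inequality is strict if two distinct points of $\Delta$ can be joined by an embedded arc, with interior in $B^\circ$, along which the vanishing cycles at one end are carried to the vanishing cycles at the other end.
\end{proposition}

\proof
Let $F'$ be obtained from $F$ by replacing the puncture $h$ by a boundary circle $\partial$. Let $\Mod(F')$ be the group of mapping classes that fix the punctures and fix $\partial$ pointwise. We recall the action of this group on the line, due to Nielsen and Thurston (see \cite{SW}).

Choose a hyperbolic metric on $F'$ with geodesic boundary and cusps. The universal covering compactifies to a closed disc. Fix a lift $\ell$ of $\partial$, and let $I$ be the complement of the closure of $\ell$ in the boundary circle of the disc. This is an open interval. Each element of $\Mod(F')$ has a lift that fixes $\ell$ pointwise, and this gives an action on $I$. The central element $T_\partial$ acts as a generator of the stabilizer of $\ell$ in the deck group, hence without fixed points. So for a suitable identification $I=\RR$ we get a homomorphism $\Mod(F')\ra\mathscr{H}$ with $T_\partial\mapsto\zeta$.

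Consider a product of twists about disjoint curves on $F$, regarded as curves on $F'$. None of them is parallel to $\partial$. So there is an essential arc from $\partial$ to itself that misses them all. Lift it to an arc starting on $\ell$. Its other endpoint lies in $I$ and is fixed. Thus \emph{every such product of twists has a fixed point in $\RR$}.

Let $L$ be the normal bundle of $h$, and let $L^\times$ be the complement of its zero section. A nonzero tangent vector at $h$ parametrizes the circle $\partial$. The monodromy therefore lifts to a homomorphism
$$
\pi_1(L^\times|B^\circ)\lra\Mod(F'),
$$
which sends the loop in the fiber $\CC^\times$ to $T_\partial^{\pm1}$. Choose a standard system of generators $a_i,b_i,c_j$ for $\Pi$. Lift the $a_i,b_i$ arbitrarily to $L^\times$. Lift each $c_j$ by means of a trivialization of $L$ on a full disc around the corresponding point of $\Delta$. Near the section $h$ the family is trivial over this disc, so the lift of $c_j$ acts as a product of twists about the vanishing cycles. The product $\prod[a_i,b_i]\prod c_j$ of the lifts is the $\pm\deg(L)$-th power of the fiber loop. Since $\deg(L)=h^2$, Lemma \ref{milnor-wood} gives the inequality.

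Given an arc as in the statement, choose the base point on it, and choose the generators so that $c_1,c_2$ follow its two halves. Then $c_1c_2$ also acts as a product of twists about disjoint curves, and so has a fixed point. Lemma \ref{milnor-wood} now applies with $r-1\geq 2$ in place of $r$.
\qed

\begin{definition}
A stable family is \emph{extremal} if every singular fiber has exactly one node, and some marked section satisfies $-h^2=2g-2+r$.
\end{definition}

The simplest example is the universal family $\Mbar_{0,5}\ra\Mbar_{0,4}$, where $g=0$, $r=3$ and $h^2=-1$.

\begin{theorem}
\label{distinct}
In an extremal family, distinct cusps $c\neq c'$ have distinct vanishing cycles $\gamma_c\neq\gamma_{c'}$.
\end{theorem}

\proof
Suppose $\gamma_c=\gamma_{c'}$, and let $A\subset\HH$ be the geodesic from $c$ to $c'$. Its image in $B^\circ$ runs straight into a puncture at both ends. These two ends are distinct rays, because $\Pi$ has no element of order two. So the image has only finitely many self-intersections, and the set
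$$
\Omega=\{\pi\in\Pi\mid \pi\neq 1,\ \pi A\cap A\neq\emptyset\}
$$
is finite. The set $\Omega'=\{\pi\in\Pi\mid \pi c=c'\}$ is empty or a coset of $\Pi_c$, and it does not contain the identity. By M.\ Hall's Theorem \cite{Hall}, finitely generated subgroups of a free group are closed in the profinite topology. So there is a subgroup $\Pi'\subset\Pi$ of finite index $d$ that misses $\Omega\cup\Omega'$.

Let $B'\ra B$ be the corresponding covering, which is \'etale over $B^\circ$. The pullback of $\shC$ is a stable family over $B'$. Both $-h^2$ and $2g-2+r=-\chi(B^\circ)$ get multiplied by $d$, so equality still holds. But now $A$ maps to an embedded arc joining two distinct points with singular fiber, and the vanishing cycles at its ends agree. This contradicts Proposition \ref{inequality}.
\qed

%===========================================================
\section{Existence of extremal families}
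\label{EXISTENCE}

In this section the ground field is $\Qbar$, and $B$ is a connected smooth projective curve. A family over $\Qbar$ is called extremal if its complexification is. The \emph{contact order} of two distinct sections of a ruled surface at $b\in B$ is their local intersection number in the fiber over $b$.

Any $\nu\geq 3$ distinct sections of a ruled surface have a unique \emph{stable model} \cite{Knudsen}. We shall use the following simple case. Suppose that in some fiber there is exactly one point where sections meet, that the sections through this point have pairwise the same contact order $m$, and that at least two sections avoid it. Then the stable fiber has exactly one node, of thickness $m$. The new component carries the sections that met, and $v/t^m$ is a coordinate on it, where $v$ is a fiber coordinate vanishing along one of them.

We regard rational functions on $B$ as sections of $B\times\PP^1$.

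\begin{definition}
\label{normal position}
Let $0,1,\infty,f_1,\ldots,f_n$ be distinct sections of $B\times\PP^1$, and let $\Sigma\subset B$ be the finite set over which they fail to be disjoint. They are \emph{in normal position} if for each $b\in\Sigma$ there are $s(b)\in\Xi$ and $m(b)\geq 1$ as follows: any two of the sections through the point $(b,s(b))$ have contact order exactly $m(b)$, and no two sections meet elsewhere in this fiber.
\end{definition}

\begin{proposition}
\label{add section}
If $0,1,\infty,f_1,\ldots,f_n$ are in normal position, there is a further section $h$ such that the stable model of all $n+4$ sections is an extremal family.
\end{proposition}

\proof
By Theorem \ref{belyi} there is a Belyi map $h$ that takes the value $s(b)$ with index $m(b)$ at each $b\in\Sigma$. We also prescribe $h(b_0)=0$ at some point $b_0\notin\Sigma$. This ensures that $h$ differs from each $f_i$. Let $\shC\ra B$ be the stable model, and let $\shC\ra B\times\PP^1$ be the contraction defined by the three constant sections.

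For $b\in B$ let $\mu(b)$ be the largest contact order of $h$ with one of the other $n+3$ sections. The stable fiber is singular precisely if $\mu(b)>0$; here we use that $h(b)=s(b)$ for $b\in\Sigma$. Let $v$ be a local coordinate on $\PP^1$ at $h(b)$. The component of the stable fiber that carries $h$ is obtained by rescaling around $h$ until the nearest other section becomes visible. So $w=(v-v(h))/t^{\mu(b)}$ is a fiber coordinate on $\shC$ along the section $h$. As relative differentials, $dv=t^{\mu(b)}dw$. This gives
$$
-h^2=\deg(h^*\omega_{\shC/B})=-2\deg(h)+\sum_{b\in B}\mu(b),
$$
where the self-intersection is taken on $\shC$.

Put $Z=h^{-1}(\Xi)$, so that $\Sigma\subset Z\subset\Delta$, and let $e(b)$ be the ramification index of $h$ at $b\in Z$. Then $\sum_{b\in Z}e(b)=3\deg(h)$. Since $h$ is unramified outside $Z$, the Riemann--Hurwitz Formula reads $\deg(h)=2g-2+|Z|$. Combining these equations we get
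$$
-h^2=(2g-2+r)+\sum_{b\in Z}\bigl(\mu(b)-e(b)\bigr)+\sum_{b\in\Delta\smallsetminus Z}\bigl(\mu(b)-1\bigr).
$$
Every term in the two sums is nonnegative. By Proposition \ref{inequality} they all vanish, and $-h^2=2g-2+r$.

It remains to count nodes. Over $b\in\Delta\smallsetminus\Sigma$ the old sections are disjoint and $h$ meets exactly one of them, so there is one node. Over $b\in\Sigma$ the contact order of $h$ with each section through $(b,s(b))$ is at least $m(b)$, and at most $\mu(b)=e(b)=m(b)$. So all sections through this point, including $h$, have pairwise contact order $m(b)$. Again there is exactly one node.
\qed

\medskip
The last step explains why the exact ramification indices are needed. If $h$ were more ramified at $b\in\Sigma$, the fiber would acquire a second node. Next we show that normal position is easy to achieve.

\begin{proposition}
\label{three sections}
Let $P\ra B$ be a geometrically ruled surface with distinct sections $\sigma_1,\ldots,\sigma_n$, $n\geq 2$, that take at least $n-1$ distinct values in every fiber. Then there are sections $s_0,s_1,s_\infty$ with the following property. Identify the generic fiber with $\PP^1$ so that they become $0,1,\infty$, and let $f_i$ be the rational function corresponding to $\sigma_i$. Then $0,1,\infty,f_1,\ldots,f_n$ are in normal position. Moreover, $\Sigma$ contains every point over which two of the $n+3$ sections meet in $P$.
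\end{proposition}

\proof
By the approximation theorem, we can prescribe finitely many jets of a section of $P$. Suppose that $\sigma_i,\sigma_j$ meet over $b$ with contact order $m$, say $\sigma_j-\sigma_i=at^m+\ldots$ in a fiber coordinate, with $a\neq 0$. We demand $s_0-\sigma_i=2at^m+\ldots$ at each such point. Next choose $s_1$ to avoid all previous sections in the finitely many fibers where these are not disjoint. Then choose $s_\infty$ in the same way. In each step we also ask the new section to avoid the previous ones in one further fiber, so that all sections are distinct.

In each fiber there is now at most one point where sections meet. The sections through such a point form a set of the form
$$
\{\sigma_i,\sigma_j,s_0\},\qquad\{\sigma_i,s\}\qquad\text{or}\qquad\{s,s'\},
$$
with $s,s'\in\{s_0,s_1,s_\infty\}$. They have pairwise the same contact order $m$, and at least two sections avoid the point. So the corresponding stable fiber has one node, of thickness $m$. In all three cases, one component carries exactly one of $s_0,s_1,s_\infty$, and the other component carries two.

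Forgetting the $\sigma_i$ gives a morphism from the stable model to $B\times\PP^1$. It maps the second component isomorphically to the fiber, and it contracts the first to a point $(b,s(b))$ with $s(b)\in\Xi$. If $v$ is a local coordinate at $s(b)$, then $v/t^m$ is a coordinate on the contracted component. The sections on this component are disjoint in the stable model, so their images have pairwise contact order exactly $m$.
\qed

\begin{theorem}
\label{existence}
Let $X$ be an integral surface over $\Qbar$. Then there is an extremal family $\shC\ra B$ over $\Qbar$, a connected finite \'etale covering $U'\ra U$ and a dominant rational map $U'\dashrightarrow X$.
\end{theorem}

\proof
We may assume that $X$ is smooth and projective, and embedded so that it is not a plane. A general projection $X\ra\PP^2$ is finite, and its branch curve $R$ is irreducible and has only nodes and ordinary cusps (\cite{CF}, Theorem 1.1). Being general, the projection can be chosen over $\Qbar$. The degree $n$ of $R$ is at least two, because the affine plane is simply connected.

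A line that meets $R$ in at most $n-2$ points is a bitangent, an inflectional tangent, a tangent at a singular point, a line through two singular points, or a tangent passing through a singular point. There are only finitely many such lines. Choose a point $o\in\PP^2(\Qbar)$ outside these lines and outside $R$. Its blowing-up is ruled over $\PP^1$. After a finite base change $B\ra\PP^1$ we obtain a geometrically ruled surface $P\ra B$, on which the preimage of $R$ is a union of $n$ sections $\sigma_i$. They take at least $n-1$ distinct values in every fiber.

Propositions \ref{three sections} and \ref{add section} now produce an extremal family $\shC\ra B$. It agrees with $P$ over $B^\circ$, so $U$ is an open subset of $P\smallsetminus\bigcup\sigma_i$. Hence $U\times_{\PP^2}X\ra U$ is finite and \'etale, and each connected component $U'$ of the fiber product dominates $X$.
\qed

%===========================================================
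\section{The boundary of an extremal family}
\label{BOUNDARY}

In this section and the next two, $\shC\ra B$ is an extremal family over $\CC$. Choose a base point $u\in F\subset U$, and put
$$
G=\pi_1(U,u),\qquad S=F\smallsetminus\{u\}.
$$
So $S$ is a sphere with $\nu+1$ punctures. The family is a pullback of the universal family $\Mbar_{0,\nu+1}\ra\Mbar_{0,\nu}$, see \cite{Knudsen}. In particular $\shC$ is projective. On fundamental groups we get a commutative diagram with exact rows
$$
\begin{array}{ccccccccc}
1&\lra&\pi_1(F,u)&\lra&G&\lra&\Pi&\lra&1\\
&&\|&&\downarrow&&\downarrow\\
1&\lra&\pi_1(F,u)&\lra&\Mod(S)&\lra&\Mod(F)&\lra&1,
\end{array}
$$
where the second row is the Birman sequence. An element of $\Pi$ that acts trivially on $F$ fixes all vanishing cycles. By Theorem \ref{distinct} it fixes all cusps, so it is trivial. Hence the vertical maps are injective, and we regard $G$ as a subgroup of $\Mod(S)$.

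The irreducible components $D_i$ of $D=\shC\smallsetminus U$ are the marked sections and the two components of each singular fiber. Let $D_i^\circ\subset D_i$ be the complement of the other components, and let $W_i\subset U$ be a tubular neighborhood of $D_i^\circ$ with the zero section removed. A \emph{collar} is a connected component of the preimage of some $W_i$ in the universal covering $\tilde U$. Each collar has a well-defined \emph{meridian} in $G$, given by a small loop around $D_i^\circ$.

A point of $D_i^\circ$ corresponds to a stable curve with $\nu+1$ marked points and a single node. So each collar determines a curve $y$ on $S$, namely the one that gets pinched, and its meridian is $T_y^m$. There are two cases:
\begin{enumerate}
\item If $D_i$ is a marked section $p$, then $y$ encloses the two punctures $u$ and $p$, and $m=1$.
\item If $D_i$ lies in a singular fiber, then the collar lies over a cusp $c$, and $m$ is the thickness of the node. The curve $y$ becomes $\gamma_c$ when the puncture $u$ is filled in. The side of $y$ that contains $u$ is the one corresponding to $D_i$.
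\end{enumerate}
Let $\YY$ be the set of all curves on $S$ that arise in this way. It is invariant under $G$. The following consequence of extremality is all that we shall use from now on.

\begin{proposition}
\label{collars}
The $G$-equivariant map from the set of collars to $\YY$ is bijective.
\end{proposition}

\proof
Let $W,W'$ be collars with the same curve $y$. Fill in the puncture $u$. In case (i) the curve becomes a loop around $p$, and in case (ii) it becomes $\gamma_c$. By Theorem \ref{distinct}, the two collars therefore belong to the same section, or they lie over the same cusp $c$. In the latter case the position of $u$ shows that they belong to the same component of the fiber. So $W'=qW$ for some $q\in G$ with $q(y)=y$, and in case (ii) the image of $q$ in $\Pi$ lies in $\Pi_c$. We must show that $q$ belongs to the stabilizer $G_W$ of $W$. After moving the base point, we may assume that $u\in W_i$ and that $G_W$ is the image of $\pi_1(W_i,u)$.

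In case (i) the group $G_W$ surjects onto $\Pi$, because $D_i^\circ=B^\circ$. In case (ii) it surjects onto $\Pi_c$, because the fiber is reduced and so the meridian maps to a generator. Multiplying by an element of $G_W$, we may thus assume that $q\in\pi_1(F,u)$.

Let $F_y\subset F$ be the side of $y$ that contains $u$. Its fundamental group lies in $G_W$. Indeed, in case (i) it is generated by the meridian, and in case (ii) the subsurface $F_y$ is a nearby copy of $D_i^\circ$. As a mapping class, $q$ fixes $y$ and all punctures, so it preserves the subgroup $\pi_1(F_y,u)\subset\pi_1(F,u)$. On the other hand, a point-pushing class acts on $\pi_1(F,u)$ by conjugation. So $q$ normalizes $\pi_1(F_y,u)$.

Now $F_y$ is a disc that contains some, but not all, of the punctures of $F$. So $\pi_1(F_y,u)$ is a nontrivial free factor of $\pi_1(F,u)$, and such a subgroup is its own normalizer. Hence $q\in\pi_1(F_y,u)\subset G_W$.
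\qed

%===========================================================
\section{Kummer coverings}
\label{KUMMER}

Let $G_1\subset G$ be a normal subgroup of finite index. Choose an integer $k\geq 4$ that is divisible by $m\cdot[G:G_1]$ for the thickness $m$ of every node. Let $G(k)$ be the kernel of
$$
G\lra\Mod(S)=\pi_1(M_{0,\nu+1})\lra H_1(M_{0,\nu+1},\ZZ/k\ZZ),
$$
and put $H=G_1\cap G(k)$. This is a normal subgroup of finite index. By the choice of $k$ it contains the elements
$$
\tau_y=T_y^k,\qquad y\in\YY.
$$
Let $V\ra U$ be the finite \'etale covering corresponding to $H$, and let $Y$ be the normalization of $\shC$ in $V$. It is a projective surface, being finite over $\shC$. Since $H$ does not meet the collars in any special way, we can describe $Y$ by a local computation.

\begin{proposition}
\label{smooth}
The surface $Y$ is smooth, and $Y\smallsetminus V$ is a divisor with normal crossings. In the collar belonging to $y\in\YY$, a small loop in $V$ around this divisor represents $\tau_y$.
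\end{proposition}

\proof
Let $y\neq w$ be disjoint curves on $S$. We claim that $T_y^aT_w^b\in G(k)$ is possible only if $k$ divides $a$ and $b$. Choose two punctures on the side of $y$ away from $w$, one puncture between $y$ and $w$, and one beyond $w$. Forget all others. Then $T_w$ becomes trivial, and $T_y$ becomes a loop around one of the three punctures of $M_{0,4}$. This loop has order $k$ in $H_1(M_{0,4},\ZZ/k\ZZ)$. So $k$ divides $a$, and by symmetry it divides $b$. The same argument applies to a single twist.

Near a point of $D_i^\circ$ the local fundamental group of $U$ is generated by $T_y^m$, and its intersection with $H$ is generated by $T_y^k$. So $Y$ is obtained there by extracting a root of order $k/m$ from the equation of $D_i$.

Now consider a point where two components of $D$ meet. It maps to a point of $\Mbar_{0,\nu+1}$ lying on exactly two boundary divisors. Let $x_1,x_2$ be the pullbacks of their local equations. A local loop along which $x_1,x_2$ have winding numbers $a,b$ represents $T_y^aT_w^b$, for two distinct disjoint curves $y,w\in\YY$. By the claim, it lies in $H$ precisely if $k$ divides $a$ and $b$.

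If a section meets a singular fiber at our point, we may assume that $t,x_2$ are local coordinates on $\shC$ and $x_1=t^m$. Then $Y$ is locally given by
$$
t=\xi^{k/m},\qquad x_2=\eta^k.
$$
If the point is a node, we may assume that $\shC$ is given by $x_1x_2=t^m$. Then $Y$ is locally given by
$$
x_1=\xi^k,\qquad x_2=\eta^k,\qquad t=(\xi\eta)^{k/m}.
$$
Indeed, in both cases the formulas define a finite map from a neighborhood of the origin in $\CC^2$, which is unramified over $U$ and belongs to the correct subgroup. So $\xi,\eta$ are local coordinates on $Y$, and $Y\smallsetminus V$ is given by $\xi\eta=0$.
\qed

\begin{proposition}
\label{stein}
The surface $Y$ admits a finite morphism to a product of curves of genus at least two. Its universal covering is a Stein manifold.
\end{proposition}

\proof
Any four of the $\nu+1$ marked points define a cross-ratio $\lambda_j:\shC\ra\PP^1$, $j\in J$. No curve in $\shC$ is contracted by all $\lambda_j$. For a curve that dominates $B$, take a nonconstant cross-ratio of four sections. A component of a fiber has at least three special points. Here take the cross-ratio of the moving point with three sections that project to distinct special points.

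Both $\lambda_j$ and $1-\lambda_j$ are pullbacks of units on $M_{0,\nu+1}$. Since $H\subset G(k)$, they acquire $k$-th roots on $V$. As $Y$ is normal, $\lambda_j$ lifts to a morphism from $Y$ to the Fermat curve $\Phi$ of degree $k$. The resulting morphism $Y\ra\Phi^J$ contracts no curve, so it is finite.

The universal covering of $\Phi^J$ is a polydisc. Its pullback to $Y$ is a covering space of $Y$ that is finite over the polydisc, and hence Stein. Every covering space of a Stein manifold is Stein \cite{Stein}, and the assertion follows.
\qed

%===========================================================
\section{Asphericity}
\label{ASPHERICITY}

Let $N\subset H$ be the subgroup generated by the $\tau_y$, $y\in\YY$. These elements satisfy the obvious relations
\begin{equation}
\label{conjugation}
\tau_y\tau_w\tau_y^{-1}=\tau_{\tau_y(w)},\qquad y,w\in\YY.
\end{equation}
By Dahmani's theorem, in the form of Theorem \ref{twists} in the appendix, they are a complete set of relations for $N$ once $k$ is large enough. Note that $G$ and $\YY$ do not depend on $k$. We now show that this presentation rules out spheres.

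\begin{proposition}
\label{pi2}
If $N$ is presented by the generators $\tau_y$ and the relations \eqref{conjugation}, then $\pi_2(Y)=0$.
\end{proposition}

\proof
The space $U$ is a bundle with aspherical base and fiber, so $\pi_2(V)=\pi_2(U)=0$. We thus have an exact sequence
$$
0\lra\pi_2(Y)\lra\pi_2(Y,V)\stackrel{\partial}{\lra}H,
$$
and must show that $\partial$ is injective.

A \emph{lasso} consists of a path in $V$ from the base point to the preimage of some $W_i$, followed by a small disc in $Y$ normal to the divisor $Y\smallsetminus V$, with its complex orientation. It defines an element of $\pi_2(Y,V)$. Any map $(D^2,S^1)\ra(Y,V)$ can be made transverse to the divisor and disjoint from its singular points. Joining the finitely many intersection points to the base point, we see that the classes of lassos generate $\pi_2(Y,V)$.

The path of a lasso lifts to a path in $\tilde U$ that ends in a collar. Two lassos that end in the same collar have the same class. Indeed, one can slide the normal disc along a path within the collar, and $\tilde U$ is simply connected. By Proposition \ref{collars} we therefore get well-defined generators $e_y\in\pi_2(Y,V)$, indexed by the curves $y\in\YY$. The action of $q\in H=\pi_1(V)$ is given by $q\cdot e_y=e_{q(y)}$. By Proposition \ref{smooth} we have $\partial e_y=\tau_y$.

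In any relative second homotopy group, $aba^{-1}=(\partial a)\cdot b$ holds (\cite{Hatcher}, Lemma 4.39). In our case this says
$$
e_ye_we_y^{-1}=e_{\tau_y(w)}.
$$
So by assumption there is a homomorphism $N\ra\pi_2(Y,V)$ with $\tau_y\mapsto e_y$. It is surjective, and its composition with $\partial$ is the inclusion $N\subset H$. Hence $\partial$ is injective.
\qed

\begin{theorem}
\label{aspherical}
Let $\shC\ra B$ be an extremal family over $\CC$, and let $U'\ra U$ be a connected finite \'etale covering. Then there is a connected finite \'etale covering $V\ra U'$ such that the normalization $Y$ of $\shC$ in $V$ is a smooth projective surface whose universal covering is a contractible Stein manifold.
\end{theorem}

\proof
Choose a normal subgroup $G_1\subset G$ of finite index contained in $\pi_1(U')$. Choose $k$ as in Section \ref{KUMMER}, and so large that Theorem \ref{twists} applies to $G$ and $\YY$. The resulting covering $V$ factors through $U'$. By Propositions \ref{smooth} and \ref{stein}, the surface $Y$ is smooth and projective, and its universal covering $\tilde Y$ is Stein.

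By the theorem of Andreotti and Frankel \cite{AF}, a Stein surface has $H_i(\tilde Y,\ZZ)=0$ for $i\geq 3$. Proposition \ref{pi2} and the Hurewicz Theorem give $H_2(\tilde Y,\ZZ)=\pi_2(Y)=0$. Thus $\tilde Y$ is simply connected and acyclic, and hence contractible.
\qed

%===========================================================
\section{Algebraic surfaces}
\label{SURFACES}

We can now assemble the proof of the main result.

\begin{theorem}
\label{main}
Let $X$ be an integral proper surface over $\Qbar$. Then there is a connected smooth projective surface $Y$ over $\Qbar$ and a surjective morphism $Y\ra X$ such that the universal covering of $Y(\CC)$ is a contractible Stein manifold.
\end{theorem}

\proof
By Chow's Lemma we may assume that $X$ is projective. Choose finite morphisms $X\ra\PP^2$ and $A\ra\PP^2$, where $A$ is an abelian surface. Let $X'$ be an irreducible component of $X\times_{\PP^2}A$ of dimension two, with its reduced structure. It surjects onto $X$, and it contains no rational curve, because it is finite over $A$.

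Theorem \ref{existence} gives an extremal family over $\Qbar$ and a connected finite \'etale covering $U'\ra U$ with a dominant rational map to $X'$. Apply Theorem \ref{aspherical} to the complexification. Finite \'etale coverings do not change under extensions of algebraically closed fields of characteristic zero (\cite{SGA1}, Expos\'e XIII). So $V\ra U'$, and with it $Y$, is defined over $\Qbar$. We obtain a dominant rational map $Y\dashrightarrow X'$.

This map becomes a morphism after blowing up points on the smooth surface $Y$. The exceptional curves are rational, so they are contracted in $X'$. Hence the map was already a morphism, and the composition $Y\ra X'\ra X$ is surjective.
\qed

\medskip
In the language of \cite{Schroeer}, the theorem takes the following form.

\begin{corollary}
\label{cofinal}
Let $X_0$ be an integral proper surface over $\Qbar$, and write $\TSC(X_0)=\varprojlim X_\lambda$ as the limit of its normalizations in the finite extensions of its function field. Then the indices $\lambda$ for which the minimal resolution of $X_\lambda$ is an aspherical projective surface form a cofinal subset.
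\end{corollary}

\proof
Given $\lambda$, choose $Y\ra X_\lambda$ as in Theorem \ref{main}. Embed the function field of $Y$, over that of $X_\lambda$, into the chosen separable closure. This gives an index $\mu\geq\lambda$ and a birational morphism $Y\ra X_\mu$. An aspherical projective surface contains no rational curve, since the class of such a curve would be a nonzero spherical homology class. So $Y$ is the minimal resolution of $X_\mu$.
\qed

\begin{corollary}
\label{deformation}
Every smooth complex projective surface has arbitrarily small deformations that are dominated by aspherical smooth projective surfaces. Every compact K\"ahler surface is deformation equivalent to a surface with this domination property.
\end{corollary}

\proof
Embed the surface into a projective space. It defines a complex point on the Hilbert scheme, which is a scheme over $\QQ$. Let $Z$ be the smallest subvariety defined over $\Qbar$ that contains this point. Then the point lies in the smooth locus of $Z$. Using \'etale coordinates, we see that it is a limit of points of $Z(\Qbar)$ in the classical topology. Those that are close enough correspond to smooth surfaces over $\Qbar$, and Theorem \ref{main} applies to them. The second assertion follows because compact K\"ahler surfaces deform to projective ones, by Kodaira's theorem \cite{Kodaira}.
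\qed

\begin{corollary}
\label{cohomology}
Let $X$ be a connected smooth projective surface over $\Qbar$. Then there is an aspherical smooth projective surface $Y$, with fundamental group $\Gamma$, such that $H^*(X(\CC),\QQ)$ is a direct summand of the Hodge structure $H^*(\Gamma,\QQ)=H^*(Y(\CC),\QQ)$.
\end{corollary}

\proof
For $f:Y\ra X$ as in Theorem \ref{main}, the composition $f_*f^*$ is multiplication by $\deg(f)$, and both maps respect Hodge structures.
\qed

%===========================================================
\section{Appendix: Powers of Dehn twists}
\label{TWISTS}

Dahmani \cite{Dahmani} determined the relations among large powers of Dehn twists. We need his result for a set of curves that is invariant only under a subgroup of the mapping class group. His general theorem on rotating families covers this case, as we now explain. The definitions are those of \cite{Dahmani}; they are restated in \cite{DHS}, Section 1.

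A \emph{composite projection system} consists of the following data. First, a countable set $\YY$, partitioned into finitely many classes. Second, a symmetric relation on $\YY$, whose related pairs are called \emph{active}, such that any two elements of one class are active. Third, for each $y\in\YY$ a nonnegative function $d_y(x,z)$, defined when $x,z\neq y$ are active for $y$. For some constant $\theta$, the following must hold whenever the terms are defined:
\begin{enumerate}
\item[(P1)] Each $d_y$ is symmetric, satisfies the triangle inequality, and has $d_y(x,x)<\theta$.
\item[(P2)] We have $\min\{d_y(x,z),d_z(x,y)\}\leq\theta$.
\item[(P3)] For $x,z$ in one class, only finitely many $y$ in this class have $d_y(x,z)\geq\theta$.
\item[(P4)] If $x,z$ are not active, then $d_y(x,z)\leq\theta$.
\item[(P5)] Every subset $\mathscr{Z}\subset\YY$ has a finite subset $\mathscr{Z}'$ such that each element active for a member of $\mathscr{Z}$ is active for a member of $\mathscr{Z}'$.
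\end{enumerate}
Within each class, Bestvina, Bromberg and Fujiwara \cite{BBF} replace $d_y$ by a canonical modification $d_y'$. It differs from $d_y$ by at most a constant, and it comes with a further constant $\Theta$. Both constants depend only on $\theta$.

Suppose that a group $G$ acts on $\YY$, preserving the classes, the relation and the functions. A \emph{composite rotating family} with control $\Theta_{\rm rot}$ is a family of infinite subgroups $\Gamma_y\subset G$, $y\in\YY$, with $\Gamma_{q(y)}=q\Gamma_yq^{-1}$ for all $q\in G$, such that:
\begin{enumerate}
\item[(R1)] The group $\Gamma_y$ fixes $y$. If $x$ is not active for $y$, then $\Gamma_y$ fixes $x$ and commutes with $\Gamma_x$.
\item[(R2)] If $x\neq y$ is active for $y$, then $d_y(x,q(x))$ tends to infinity as $q$ leaves the finite subsets of $\Gamma_y$.
\item[(R3)] If $x,y,z$ lie in one class and $d'_y(x,z)\leq\Theta$, then $d'_y(x,q(z))\geq\Theta_{\rm rot}$ for all $q\neq 1$ in $\Gamma_y$.
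\end{enumerate}

\begin{theorem}[Dahmani \cite{Dahmani}, Theorem 2.2]
\label{dahmani}
Given a composite projection system, the following holds for every composite rotating family with sufficiently large control. The subgroup of $G$ generated by the $\Gamma_y$ is the quotient of their free product by two kinds of relations: the groups $\Gamma_x$ and $\Gamma_y$ commute if $x,y$ are not active, and $qq'q^{-1}$ equals the corresponding element of $\Gamma_{q(x)}$ for all $q\in\Gamma_y$ and $q'\in\Gamma_x$.
\end{theorem}

The underlying decomposition into iterated amalgams is summarized in \cite{DHS}, Theorem 3.1. Here is the consequence used in Section \ref{ASPHERICITY}.

\begin{theorem}
\label{twists}
Let $S$ be a sphere with at least five punctures, $G\subset\Mod(S)$ a subgroup, and $\YY$ a $G$-invariant set of curves on $S$. Then there is a number $k_0$ with the following property. If $k\geq k_0$ and all $\tau_y=T_y^k$, $y\in\YY$ lie in $G$, then the group they generate has the presentation
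$$
\langle\,\tau_y,\ y\in\YY\ \mid\ \tau_y\tau_w\tau_y^{-1}=\tau_{\tau_y(w)},\ y,w\in\YY\,\rangle.
$$
\end{theorem}

\proof
Put two curves into the same class if they induce the same partition of the punctures. There are finitely many classes, and $G$ preserves each of them. Two distinct curves in one class must cross, since otherwise they would bound an annulus without punctures. Call two curves active if they are equal or cross. Let $d_y(x,z)$ be the diameter of the union of the projections of $x$ and $z$ to the curve graph of the annulus around $y$, in the sense of Masur and Minsky \cite{MM}.

For the set of all curves on $S$, the conditions (P1)--(P5) hold with a suitable $\theta$; see \cite{Dahmani} and, for punctured surfaces, \cite{DHS}. Here (P2) is Behrstock's inequality \cite{Behrstock}. Condition (P3) follows from the fact that any two curves have large projection distance in only finitely many annuli. Condition (P5) holds because increasing chains of filled subsurfaces terminate. Each of the five conditions passes to arbitrary subsets of curves. So $\YY$ is a composite projection system with an action of $G$, and it does not depend on $k$.

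Put $\Gamma_y=\langle T_y^k\rangle$. These groups are infinite and are permuted correctly under conjugation, and (R1) is clear. There is a constant $C$ with
$$
d_y(x,T_y^n(x))\geq|n|-C
$$
for all $x$ crossing $y$ and all integers $n$ (\cite{MM}, Section 2.4). This gives (R2). Together with the triangle inequality it gives (R3), with a control that differs from $k$ by a constant. So Theorem \ref{dahmani} applies for large $k$. If $y,w$ are disjoint, then $\tau_y(w)=w$, so its commutation relations are special cases of the displayed relations.
\qed

%===========================================================
\end{document}
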